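\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\F}{\mathscr F}
\newcommand{\U}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Stable fluctuations of the nonlinear SHE]{From Gaussian to stable fluctuations for the nonlinear stochastic heat equation in dimensions three and higher}
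\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the stochastic heat equation in $d\ge3$ with a Lipschitz noise coefficient. Gu and Li proved convergence to stationarity and an Edwards--Wilkinson limit when the coupling is small. We treat every coupling below the weak disorder threshold set by the slope of the coefficient at large scales. In this range (i) the solution approaches a stationary solution at a polynomial rate; (ii) for asymptotically linear coefficients, the fluctuations are Gaussian up to and including the $L^2$ threshold, and above it they solve a heat equation driven by $\alpha$-stable white noise, with $1+2/d<\alpha<2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Let $d\ge3$ and let $u$ be the mild It\^o--Walsh solution of
\begin{equation}\label{e.she}
\partial_tu=\Delta u+\beta\sigma(u)\dot W_\phi,\qquad u(0,\cdot)\equiv1,
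\end{equation}
on $\R^d$. The noise $\dot W_\phi$ is the spatial convolution of a spacetime white noise $\dot W$ with a nonzero function $0\le\phi\in C_c^\infty(\R^d)$. Its spatial covariance is $R(x)=\int\phi(x+y)\phi(y)\dd y$. The function $\sigma$ is Lipschitz and $\sigma(1)\ne0$.

By the comparison principle, $u$ stays in the closure $I$ of the component of $\{\sigma\neq0\}$ containing $1$. Replacing $\sigma$ by $|\sigma|\one_I$ does not change the law of $u$, and we assume that this has been done. Thus $\sigma\ge0$, and $\{\sigma>0\}$ is an interval. The relevant size of $\sigma$ is its large-scale Lipschitz constant
\[
\ell=\inf\Big\{b\ge0:\ \sup_{x,y}\big(|\sigma(x)-\sigma(y)|-b|x-y|\big)<\infty\Big\}.
\]
We call $\sigma$ \emph{asymptotically linear} if
\begin{equation}\label{e.A}
\ell_\pm=\lim_{x\to\pm\infty}\sigma(x)/|x|\ \text{ exist, and }\ \max(\ell_+,\ell_-)=\ell .
\end{equation}
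This holds if $\sigma$ differs by a bounded function from a $C^1$ function whose derivative has limits at $\pm\infty$. Examples with $I=[0,\infty)$ and $\ell=1$ are $x+x/\log(2+x)$, and $x+A\sin^2x$ with any $A>0$.

The thresholds come from the linear equation. Let $\cZ^b_t$ solve $\partial_t\cZ=\Delta\cZ+b\cZ\dot W_\phi$ with $\cZ_0=\delta_0$, and let $M_t^b=\int\cZ^b_t$, a positive martingale. Let $\beta_2$ be the supremum of the $b$ for which $M^b$ is bounded in $L^2$, and $\beta_c$ the supremum of those for which it is uniformly integrable. Set
\[
\alpha(b)=\sup\big\{p\ge1:\ \sup\nolimits_t\E(M^b_t)^p<\infty\big\}.
\]
By Proposition~\ref{p.linear} below, $\beta_2<\beta_c$, $\alpha(\beta_2)=2$, and $1+2/d<\alpha(b)<2$ for $\beta_2<b<\beta_c$.

We begin with the large time behavior.

\begin{theorem}\label{t.1}
Assume $\beta\ell<\beta_c$. There are a spacetime stationary solution $Z$ of the equation in \eqref{e.she} and a number $\eta>0$ such that, for every $p\in[1,2]$ with $p<\alpha(\beta\ell)$,
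\[
\|u(t,x)-Z(t,x)\|_{L^p(\Omega)}\le C_p(1+t)^{-\eta}.
\]
Moreover, $u(t,\cdot)\Rightarrow Z(0,\cdot)$ in $C(\R^d)$ as $t\to\infty$.
\end{theorem}

For $t>0$ and $g\in C_c^\infty(\R^d)$, put
\[
X_\eps(t,g)=\int_{\R^d}\big(u(t/\eps^2,x/\eps)-1\big)g(x)\dd x .
\]
For $1<\alpha<2$ and $|\varrho|\le1$, the stable white noise $\dot\Lambda_{\alpha,\varrho}$ is defined by
\[
\E e^{i\int G\,\dd\Lambda_{\alpha,\varrho}}=e^{-\int\Xi_{\alpha,\varrho}(G(s,y))\dd s\dd y},\qquad
\Xi_{\alpha,\varrho}(\lambda)=|\lambda|^\alpha\big(1-i\varrho\tan\tfrac{\pi\alpha}2\sgn\lambda\big).
\]
Given a noise $\xi$, let $\U[\xi](t,g)=\int\U(t,x)g(x)\dd x$, where $\partial_t\U=\Delta\U+\xi$ and $\U(0,\cdot)=0$. The limits below are in law as $\eps\to0$, jointly for finitely many pairs $(t,g)$.

\begin{theorem}\label{t.2}
{\rm(i)} If $\beta\ell<\beta_2$, then $\eps^{1-d/2}X_\eps\Rightarrow\U[\beta\nu_\sigma\dot W]$, where
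\[
\nu_\sigma^2=\int\E[\sigma(Z(0,0))\sigma(Z(0,x))]R(x)\dd x.
\]

Suppose next that $\sigma$ is asymptotically linear and $\beta_2\le\beta\ell<\beta_c$, and let $\alpha=\alpha(\beta\ell)$. There is a function $\mathcal L$, slowly varying at $0$, such that
\[
\widetilde X_\eps=\frac{X_\eps}{\eps^{\,d-(d+2)/\alpha}\mathcal L(\eps)}
\]
has the following limits.

{\rm(ii)} If $\beta\ell=\beta_2$, then $\widetilde X_\eps\Rightarrow\U[\dot W]$.

{\rm(iii)} If $\beta_2<\beta\ell<\beta_c$ and $\ell_+\neq\ell_-$, then
\[
\widetilde X_\eps\Rightarrow\U[\dot\Lambda_{\alpha,\varrho}],\qquad\varrho=\sgn(\ell_+-\ell_-).
\]
This covers every such $\sigma$ that has a zero. If instead $\ell_+=\ell_-$, there are numbers $\varrho_\eps\in[-1,1]$ such that $\widetilde X_\eps\Rightarrow\U[\dot\Lambda_{\alpha,\varrho}]$ along every sequence on which $\varrho_\eps\to\varrho$.
\end{theorem}

In (iii), neither $\mathcal L$ nor $\varrho_\eps$ can in general be replaced by a constant; see Remark~\ref{r.sharp}. The threshold $\beta_c$ cannot be raised, since $u(t,x)\to0$ in probability when $\sigma(x)=x^+$ and $\beta>\beta_c$ \cite{MSZ,CNN}. We do not treat the endpoint $\beta\ell=\beta_c$, and we do not know whether $\ell$ can be replaced by $\max(\ell_+,\ell_-)$ in (ii) and (iii) when the two differ.

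\subsection{Context}
Gu and Li \cite{GL} proved the convergence in law in Theorem~\ref{t.1}, and part (i) of Theorem~\ref{t.2}, for sufficiently small $\beta$. Invariant measures were studied further in \cite{CE,COTX,JKKM}, under weak noise conditions on the Lipschitz constant that make an $L^2$ theory available. Gaussian limits for long-range noise and in $d=2$ are in \cite{GHL,DG}. On the lattice, the ergodic theory of interacting diffusions by $L^1$ coupling goes back to \cite{Sh,CG}. Our proof of Theorem~\ref{t.1} makes such a coupling quantitative without second moments.

For the linear equation and the directed polymer, the Edwards--Wilkinson limit holds for $\beta<\beta_2$ \cite{CNN,LZ}; see \cite{GRZ} for small $\beta$. Beyond $\beta_2$, Junk \cite{J1} found the fluctuation exponent of the lattice polymer. Junk and Lacoin \cite{JL1,JL2} determined the tail of its partition function up to constants, and the growth of its critical moments. A stable limit is predicted in \cite{J1}; see also \cite{CSZ}. These works use the polymer representation, which \eqref{e.she} lacks. The main point of this paper is to identify the limit for the nonlinear equation at and beyond $\beta_2$.

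Several of our tools are borrowed. The convex comparison in Lemma~\ref{l.basic} follows \cite{CFG}, and the association argument in Lemma~\ref{l.CO} is from \cite{CKNP}. Lemma~\ref{l.renewal} is modeled on the $L^p$ renewal criterion of \cite{J2}. The facts in Proposition~\ref{p.linear} are known on the lattice \cite{BS,BT,J1,JL2}. Lacking a reference in the continuum, we prove them by adapting the arguments of \cite{B,BS,BT,CH,J1}. Ehrhard's inequality \cite{E} has been applied to the distribution of convex functions before, for instance in \cite{PV}. Here it forces the limiting L\'evy measure to be a power law.

\subsection*{Organization of the paper}
Section~\ref{s.pre} collects the basic estimates. Theorem~\ref{t.1} is proved in Section~\ref{s.1} and Theorem~\ref{t.2} in Section~\ref{s.2}. Section~\ref{s.linear} treats the linear equation.

\subsection*{Notations}
(i) $A\les B$ means $A\le CB$ with $C$ independent of time and scale parameters. Constants $C$ and $c_0>0$ may change from line to line.

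(ii) $\|\cdot\|_p$ is the norm of $L^p(\Omega)$, $|\cdot|_p$ is the spatial $L^p$ norm, and $\la f,g\ra=\int fg$. The noise is defined for all real times, its filtration is $\F_s$, and $\E_s=\E[\cdot|\F_s]$.

(iii) $P_t=e^{t\Delta}$ has kernel $p_t$. For $z\in\mathbb Z^d$, $Q_z=z+[0,1)^d$ and $m_z(f)=\int_{Q_z}f$.

(iv) $[f]^2=\iint f(x)f(y)R(x-y)\dd x\dd y$. For $f\ge0$ we have $\max_zm_z(f)^2\les[f]^2\les\sum_zm_z(f)^2$.

(v) $\psi(x)=\sqrt{1+x^2}-1\asymp x^2\wedge|x|$, and $\kappa=\kappa(p)=\frac d2-\frac{d+2}{2p}$.

\section{Preliminaries}\label{s.pre}

From now on we absorb $\beta$ into $\sigma$, so that $\beta=1$, and write $\dd W$ for $\dd W_\phi$.

For a bounded predictable field $c$, let $S^c_{s,t}f$ be the solution at time $t$ of $\dd v=\Delta v\,\dd t+cv\,\dd W$ with $\F_s$-measurable data $v(s)=f$. The time $s$ may be a stopping time. By the maximum principle (see \cite{K}), $f\ge0$ implies $S^c_{s,t}f\ge0$. Also $\E_sS^c_{s,t}f=P_{t-s}f$. The difference of two solutions of the nonlinear equation has this form, with $c$ a difference quotient of $\sigma$. Hence solutions stay ordered, and
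\begin{equation}\label{e.L1}
\E_s|u(t)-u'(t)|\le P_{t-s}|u(s)-u'(s)|.
\end{equation}
If $\dd v=\Delta v\,\dd t+(cv+r)\dd W$, then Gronwall's inequality gives, for $k\geq2$,
\begin{equation}\label{e.duh}
v(t)=S^c_{s,t}v(s)+\zeta(t),\qquad\sup_x\|\zeta(t,x)\|_k\le C_{k,t-s}\sup_{s',y}\|r(s',y)\|_k,
\end{equation}
and the same holds conditionally on $\F_s$. For every $b>\ell$ we can write $\sigma(u)=cu+r$ with $|c|\le b$ and $r$ bounded.

\begin{lemma}\label{l.basic}
Let $f\ge0$, let $g\geq0$ be a bounded function or a Dirac mass, and let $F$ be convex with polynomial growth.

{\rm(i)} $S^c_{s,t}f(x)=\xi\,P_{t-s}f(x)$, where $\E_s\xi^k\le e^{C_k(t-s)}$ for every $k\in\R$.

{\rm(ii)} If $|c|\le b$, then $\E_sF(\la g,S^c_{s,t}f\ra)\le\E_sF(\la g,S^b_{s,t}f\ra)$. If $c\ge b\ge0$, the inequality is reversed.

{\rm(iii)} There is $c_1>0$ such that, if $F$ is increasing and $m_z(f)\ge1$, then $\E F(\la g,S^b_{0,t+1}f\ra)\ge\E F(c_1\la g,S^b_{0,t}\one_{Q_z}\ra)$.
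\end{lemma}

\begin{proof}
Let $v(r)=S^c_{s,r}f$. The martingale $N_r=P_{t-r}v(r)(x)$ satisfies $\dd\la N\ra_r\les N_r^2\dd r$. It is therefore $N_s$ times the stochastic exponential of a martingale with bracket at most $C(t-s)$. This gives (i).

For (ii), by approximation, take $g$ smooth and rapidly decaying and $F$ smooth. Define $g_r=(S^b_{r,t})^*g\ge0$ using an independent copy of the noise, with expectation $\E'$. The functional $h\mapsto\E'F(\la g_r,h\ra)$ solves the backward Kolmogorov equation of $S^b$. So It\^o's formula for $\Psi_r=\E'F(\la g_r,v(r)\ra)$ reads
\begin{equation}\label{e.Psi}
\dd\Psi_r=\int\E'[F'g_r]\,cv\,\dd W+\tfrac12\E'\big[F''\cdot([g_rcv]^2-b^2[g_rv]^2)\big]\dd r,
\end{equation}
with $F',F''$ evaluated at $\la g_r,v(r)\ra$. Since $R,g_r,v\ge0$, the drift has the required sign.

For (iii), average out the noise on $[0,1]$ by Jensen's inequality and use $P_1f\ge c_1\one_{Q_z}$.
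\end{proof}

The negative moments in (i) show that, for $f,f'\ge0$ and some $\theta_{t-s}\in(0,1)$,
\begin{equation}\label{e.min}
\E_s\big[S^c_{s,t}f\wedge S^{c'}_{s,t}f'\big]\ge\theta_{t-s}\,(P_{t-s}f\wedge P_{t-s}f').
\end{equation}
By time reversal, $(S^b_{s,t})^*\delta_x$ has the law of $\cZ^b_{t-s}(\cdot-x)$. Thus, if $|c|\le b$ and $M^b$ is bounded in $L^p$, part (ii) and Minkowski's inequality give
\begin{equation}\label{e.Lp}
\E_s|S^c_{s,t}f|_1^p\les|f|_1^p,\qquad\|S^c_{s,t}f(x)\|_p\les\sup_y\|f(y)\|_p .
\end{equation}

The next lemma replaces the It\^o isometry.

\begin{lemma}\label{l.cell}
Let $F=\psi$, or $F=|\cdot|^p$ with $1\le p\le2$. Let $H$ be predictable, and suppose that
\[
(\E_nH(s,y)^2)^{1/2}\le k_{n,z}P_{s-n}h_n(y)\quad\text{on }[n,n+1)\times Q_z,
\]
with constants $k_{n,z}$ and $\F_n$-measurable $h_n\ge0$. Then
\[
\E F\Big(\iint H\dd W\Big)\les\sum_{n,z}\E F\big(k_{n,z}P_2h_n(z)\big).
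\]
\end{lemma}

\begin{proof}
The bracket is at most $C\sum_{n,z}\int_n^{n+1}m_z(|H(s)|)^2\dd s$. Apply the Burkholder--Davis--Gundy inequality for the moderate function $F$. The function $F(\sqrt\cdot)$ is concave, hence subadditive, so we may separate the cells and then move $\E_n$ inside. Finally, $m_z(P_rh)\les P_2h(z)$ for $r\le1$.
\end{proof}

For the integrand $\sigma(u)$ we may take $h_n=C(1+|u(n)|)$, and for $\sigma(u)-\sigma(u')$ we may take $h_n=C|u(n)-u'(n)|$. This follows from \eqref{e.duh} and Lemma~\ref{l.basic}(i).

A \emph{flat solution} is one started from the constant $1$ at some time, and set equal to $1$ before that time.

\begin{lemma}\label{l.CO}
Let $u,u'$ be flat solutions, $\chi:\R^2\to\R$ Lipschitz, and $g\in L^1$. Then $\la g,\chi(u(t),u'(t))\ra$ equals its mean plus $\int_{-\infty}^t\int H\dd W$, where
\[
|H(s,y)|\les P_{t-s}|g|(y)\,(\sigma(u)+\sigma(u'))(s,y).
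\]
Moreover, the field $u$ is associated: increasing functionals of it are nonnegatively correlated.
\end{lemma}

\begin{proof}
The Malliavin derivative is $D_{s,y}u(t)=\sigma(u(s,y))S^c_{s,t}\delta_y$ for a bounded adapted $c$; see \cite[Section 2]{GL}. It is nonnegative, and its conditional mean given $\F_s$ is $\sigma(u(s,y))p_{t-s}(\cdot-y)$. The first claim follows from the chain rule and the Clark--Ocone formula $A=\E A+\iint\E_sD_{s,y}A\,\dd W$. For smooth increasing functions of finitely many values of $u$, the Clark--Ocone integrands are nonnegative. Since $R\ge0$, so are the covariances. Other increasing functionals are reached by approximation.
\end{proof}

Let $1+2/d<p\le2$. Since $\sum_{n\ge T}n^{-d(p-1)/2}\les T^{-p\kappa}$, the last two lemmas give, for $T\ge1$,
\begin{equation}\label{e.conc}
\big\|P_T\chi(u(t),u'(t))(0)-\E\chi(u,u')(t,0)\big\|_p\les T^{-\kappa}\sup_{n\le t}\big(\|u(n,0)\|_p+\|u'(n,0)\|_p\big).
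\end{equation}

Finally, we state what is needed about the linear equation. Put $\bar M^b_t=|S^b_{0,t}\one_{Q_0}|_1$.

\begin{proposition}\label{p.linear}
{\rm(i)} $\alpha(b')-1\ge(b/b')^2(\alpha(b)-1)$ for $0<b'<b$. In particular, $\alpha>2$ on $[0,\beta_2)$ and $\alpha<2$ on $(\beta_2,\infty)$.

{\rm(ii)} $\alpha(\beta_2)=2$ and $\beta_2<\beta_c$.

{\rm(iii)} $\alpha(b)>1+2/d$ for $b<\beta_c$.

{\rm(iv)} If $b>\beta_2$ and $q>\alpha(b)$, then $\E(\bar M^b_t)^q\ge e^{c_0t}$ for large $t$.
\end{proposition}

\section{Proof of Theorem~\ref{t.1}}\label{s.1}

Call $p$ \emph{admissible} if $1+2/d<p\le2$ and $p<\alpha(\ell)$. Such $p$ exist when $\ell<\beta_c$, and nothing else from Proposition~\ref{p.linear} is used in this section. As in \cite{GL}, we start the equation in the remote past. The theorem will follow from two propositions.

\begin{proposition}\label{p.mom}
For admissible $p$, $\sup_t\|u(t,0)\|_p<\infty$.
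\end{proposition}

\begin{proposition}\label{p.sync}
There is $\eta\in(0,\frac14]$ such that, for every admissible $p$, any two flat solutions started at times $\le0$ satisfy $\|u(t,0)-u'(t,0)\|_p\le C_p(1+t)^{-\eta}$ for $t\geq0$.
\end{proposition}

It is essential for Section~\ref{s.2} that $\eta$ does not degenerate as $p\uparrow\alpha(\ell)$.

\begin{lemma}\label{l.renewal}
Let $p$ be admissible and $\delta>0$. There are an integer $T$ and $b\in(\ell,\ell+1)$ such that
\[
k(n,z)=\E\sup\big\{(P_r\cZ^b_T(y))^p:\ r\in[n+1,n+2],\ y\in Q_z\big\},\qquad k_n=\sum_zk(n,z)
\]
satisfy $\sum_{n\ge0}k_n\le\delta$ and $k_n\le C_T(1+n)^{-1-p\kappa}$. If $\delta$ is small, then also
\begin{equation}\label{e.open}
\sup_t\|M^b_t\|_p<\infty,\qquad\int_0^\infty\sum_z\E\,m_z(\cZ^b_t)^p\dd t<\infty.
\end{equation}
\end{lemma}

\begin{proof}
Gaussian bounds give
\[
k_n\les\E\Big[M^b_T\,\min\big\{(1+n)^{-d/2}M^b_T,\ \max_zm_z(\cZ^b_T)\big\}^{p-1}\Big].
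\]
We claim that $\max_zm_z(\cZ^\ell_T)\to0$ almost surely along integers. This is clear if $\ell=0$. Otherwise $\int_0^\infty[\cZ^\ell_t]^2\dd t<\infty$, because $M^\ell$ converges. By Lemma~\ref{l.basic}(i), given $\F_T$, the integral over $[T,T+1]$ exceeds $c_0\max_zm_z(\cZ^\ell_T)^2$ with probability at least $1/2$. The conditional Borel--Cantelli lemma proves the claim.

As $(M^\ell_T)^p$ is uniformly integrable, $\sum k_n\le\delta/2$ for $b=\ell$ and large $T$. For fixed $T$, the Feynman--Kac formula shows that $|\cZ^b_T-\cZ^\ell_T|_1\to0$ in $L^2$ as $b\downarrow\ell$. This proves the first assertion.

Let $\cZ$ be a copy of $\cZ^b_T$ independent of the noise. Apply Lemma~\ref{l.basic}(ii) on $[n+1,n+T+1]$ and Lemma~\ref{l.basic}(i) on $[n,n+1]$. For $|c|\le b$ and $f\ge0$ we get
\begin{equation}\label{e.step}
\|S^c_{n,n+T+1}f(x)\|_p\les\|\la P_1\cZ(\cdot-x),f\ra\|_p .
\end{equation}
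If $v(t)=S^{c'}_{0,t}v(0)\ge0$ with $c'$ bounded, the mild formulation and Lemma~\ref{l.cell}, conditionally on $\cZ$, give
\begin{equation}\label{e.vol}
\begin{aligned}
\E\la P_1\cZ(\cdot-x),v(n)\ra^p\les{}&\E\la\cZ(\cdot-x),P_{n+1}v(0)\ra^p\\
&+\sum_{0\le j<n}\sum_zk(n-1-j,z)\,\E\big(P_2v(j)(x+z)\big)^p .
\end{aligned}
\end{equation}
The constants in \eqref{e.step} and \eqref{e.vol} do not depend on $T$.

For $v(t)=S^b_{0,t}1$, they yield $\E(M^b_{n+T+1})^p\le C_T+C\delta\max_{j<n}\E(M^b_j)^p$, and hence the first bound in \eqref{e.open}. For $v(t)=\cZ^b_{1+t}$, integrate in $x$. Then $s_n=\E|v(n)|_p^p$ satisfies
\[
s_{n+T+1}\le C_T(1+n)^{-1-p\kappa}+C\sum_{j<n}k_{n-1-j}s_j,
\]
so $\sum s_n<\infty$. Lemma~\ref{l.basic}(i) handles noninteger times.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.mom}]
Let $A_p$ and $A_1$ be the maxima of $\|u(n,0)\|_p$ and $\|u(n,0)\|_1$ over $n\le n_0$. We bound them uniformly in $n_0$. Take $T,b$ from Lemma~\ref{l.renewal}, and write $\sigma(u)=cu+r$ with $|c|\le b$ and $r$ bounded. By \eqref{e.duh}, \eqref{e.step} and Lemmas~\ref{l.cell} and~\ref{l.CO},
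\[
\|u(n+T+1,0)\|_p\le C\|\la P_1\cZ,|u(n)|\ra\|_p+C_T\le C_TA_1+C\delta^{1/p}A_p+C_T .
\]
Fixing $\delta$ small gives $A_p\les A_1$.

To bound $A_1$, we use cancellation between the two signs. For an integer $j$, write $u(n+j)=S^cu^+(n)-S^cu^-(n)+\zeta$. By \eqref{e.min} and the identity $|x-y|=x+y-2(x\wedge y)$,
\[
\E_n|u(n+j)|\le(1-\theta_j)P_j|u(n)|+\theta_j|P_ju(n)|+C_j .
\]
Together with \eqref{e.conc}, this gives $A_1\le Cj^{-\kappa}A_p+C_j'$. Choose $j$ large.
\end{proof}

For $u,u'$ as in Proposition~\ref{p.sync}, let $\rho(t)=\E|u(t,0)-u'(t,0)|$. It is bounded, and nonincreasing for $t\ge0$ by \eqref{e.L1}.

\begin{lemma}\label{l.L1}
There is $\eta_0>0$ such that $\rho(t)\les(1+t)^{-\eta_0}$.
\end{lemma}

\begin{proof}
Fix an integer $s\ge0$ with $\omega=\rho(s)\wedge1>0$. It suffices to find an integer $T\les\omega^{-C}$ with $\rho(s)-\rho(s+T+2)\gtrsim\omega^C$, since halving $\rho$ then takes time $O(\omega^{-C})$.

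Fix an admissible $p$, a number $b>\ell$ satisfying \eqref{e.open}, and $A$ with $|\sigma(x)-\sigma(y)|\le b(|x-y|+A)$. Let $\bar u$ be the solution started at time $s$ from $u\vee u'$. Set $v=\bar u-u'$ and $v'=\bar u-u$. Both are nonnegative with mean $\rho(s)/2$, and $v-v'=u-u'$. Thus
\[
D:=\E(v\wedge v')(s+T+2,0)=\tfrac12\big(\rho(s)-\rho(s+T+2)\big),
\]
and \eqref{e.min} gives
\begin{equation}\label{e.D}
\E[P_2v(t)\wedge P_2v'(t)]\les D,\qquad s\le t\le s+T.
\end{equation}
Each of $v+A$ and $v'+A$ solves a linear equation with $|c|\le b$. By \eqref{e.Lp}, both are bounded in $L^p$.

On $[s,s+T]$, consider the martingales $N_t=P_{s+T+2-t}v(t)(0)$ and $N'_t=P_{s+T+2-t}v'(t)(0)$. Let $\Psi_t$ be the supermartingale \eqref{e.Psi} for the solution $v+A$, with $F=|\cdot|^p$, $g=p_2$ and final time $s+T$. Then $N_t^p\le\Psi_t$, $\E\Psi_s\les1$ and $\|g_t(y)\|_p\les1$. By H\"older's inequality under $\E'$,
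\[
|\dd\la N,N'\ra_t|\les J_t\dd t,\qquad|\dd\la\Psi,N'\ra_t|\les\Psi_t^{1-1/p}J_t\dd t,
\]
where
\[
J_t=\iint R(y-y')v(t,y)\,p_{s+T+2-t}(y')v'(t,y')\dd y\dd y'.
\]
Split $\int J$ into cells and argue as in Lemma~\ref{l.cell}, with the square root as the concave function. Since $\E(P_2v\,P_2v')^{1/2}\les D^{1/2}$ by \eqref{e.D} and Cauchy--Schwarz, we obtain
\begin{equation}\label{e.J}
\E\Big(\int_s^{s+T}J_t\dd t\Big)^{1/2}\les T^{1+d/4}D^{1/2}.
\end{equation}

Take $T=\lceil C\omega^{-1/\kappa}\rceil$. By \eqref{e.conc}, for large $C$ and $C_0$ the event
\[
E=\{N_s\wedge N'_s\ge\omega/4,\ \Psi_s\vee N'_s\le C_0\}
\]
has probability at least $1/2$. Let $K=(C_1/\omega)^{1/(p-1)}$ and $K'=(C_2K/\omega^2)^{1/(p-1)}$, with $C_1$ and then $C_2$ large. Define
\[
\Gamma_t=N'_t\,(N_t-K^{1-p}\Psi_t).
\]
On $E$ we have $\Gamma_s\ge\omega^2/32$. Let $\tau$ be the first time at which $\Psi_t\ge K^p$, or $N'_t\ge K'$, or $\int_s^tJ\ge c_0\omega^2$, or $t=s+T$. On $E$ and up to $\tau$, the process $\Gamma$ is bounded and has drift at least $-CJ_t$. For small $c_0$ it follows that $\E[\Gamma_\tau;E]\ge\omega^2/128$.

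In the first stopping case $\Gamma_\tau\le0$. In the second and third, $\Gamma_\tau\le KK'$, and we bound the probabilities by Doob's inequality and by \eqref{e.J}. In the last, $\Gamma_\tau\le K'(N_\tau\wedge N'_\tau)$, and \eqref{e.D} applies. Therefore
\[
\omega^2\les K(K')^{1-p}+KK'\omega^{-1}T^{1+d/4}D^{1/2}+K'D .
\]
The first term is $\omega^2/C_2$ and can be absorbed. Hence $D\gtrsim\omega^C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.sync}]
At an integer time $s$, start solutions $\bar u$ and $\underline u$ from $u\vee u'$ and $u\wedge u'$. Then $v=\bar u-\underline u\ge|u-u'|$ and $\E v=\rho(s)$. As above, $y_n=\E v(s+n,0)^p$ is bounded.

With $T,b$ from Lemma~\ref{l.renewal}, write $\sigma(\bar u)-\sigma(\underline u)=cv+r$, where $|c|\le b$ and $|r|\les v\wedge1$. Then $\|r\|_2^2\les\rho(s)$. By \eqref{e.conc}, $\|P_nv(s)(0)\|_p\les\rho(s)+n^{-\kappa}$. Now \eqref{e.duh}, \eqref{e.step} and \eqref{e.vol} give, after splitting the sum at $j=n/2$,
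\[
y_{n+T+1}\le C_T\big(\rho(s)^{p/2}+n^{-p\kappa}\big)+C\delta\sup_{j\ge n/2}y_j .
\]
For small $\delta$, iteration yields $y_n\les\rho(s)^{p/2}+n^{-p\kappa}$. Take $s=\lfloor t/2\rfloor$ and apply Lemma~\ref{l.L1}. Since $\kappa$ increases with $p$, the exponent $\eta=\min(\frac14,\frac{\eta_0}2,\kappa(p_0))$ works for all admissible $p$, where $p_0$ is any fixed admissible number.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.1}]
By Proposition~\ref{p.sync}, the flat solutions started at time $-K$ converge in $L^p$ as $K\to\infty$, and their limit $Z$ satisfies the stated bound. It is a stationary functional of the noise, it is associated, and it solves the equation by \eqref{e.L1}.

It remains to prove tightness. Let $h=1+|u(t-1)|$. Given $\F_{t-1}$, the $L^k$ norm of $\sigma(u(s,y))$ is at most $C_kP_{s-t+1}h(y)$ for $s\in[t-1,t]$. Use the mild formulation from time $t-1$ and the bound
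\[
|p_r(x)-p_r(x')|\les|x-x'|^{1/2}r^{-1/4}\big(p_{2r}(x)+p_{2r}(x')\big).
\]
On bounded sets this gives $\E_{t-1}|u(t,x)-u(t,x')|^k\les|x-x'|^{k/2}P_3h(0)^k$ for every $k\geq2$. As $\E P_3h(0)$ is bounded, Kolmogorov's criterion, applied conditionally, proves tightness.
\end{proof}

\section{Proof of Theorem~\ref{t.2}}\label{s.2}

By the mild formulation, $X_\eps(t,g)=\eps^dI_\eps(G)$, where
\[
I_\eps(G)=\iint G(\eps^2s,\eps y)\sigma(u(s,y))\dd W(s,y),\qquad G(s,y)=\one_{[0,t]}(s)P_{t-s}g(y).
\]
It suffices to find the limit of $I_\eps(G)$ for finite linear combinations $G$ of such functions.

Part (i) is now short. If $\ell<\beta_2$, then $p=2$ is admissible. By Theorem~\ref{t.1}, replacing $u$ by $Z$ changes $\eps^{(d+2)/2}I_\eps(G)$ by $o(1)$ in $L^2$. The total bracket of the resulting stochastic integral is
\[
\eps^{d+2}\iiint G(\eps^2s,\eps y)G(\eps^2s,\eps y+\eps x)R(x)\,\sigma(Z(s,y))\sigma(Z(s,y+x))\,\dd x\dd y\dd s .
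\]
As a stationary functional of white noise, $Z$ is ergodic. So the bracket converges in $L^1$ to $\nu_\sigma^2\iint G^2$, and the martingale central limit theorem applies.

For the rest of the section, assume \eqref{e.A} and $\beta_2\le\ell<\beta_c$, and write $\alpha=\alpha(\ell)$. The reflection $u\mapsto2-u$ exchanges $\ell_+$ and $\ell_-$, so we may assume $\ell_+=\ell$. Then
\begin{equation}\label{e.lower}
\sigma(x)\ge c_0(x-1+c_0),\qquad x\in\R.
\end{equation}

Here is the picture behind the proof. The integral $I_\eps(G)$ sees a spacetime volume $\eps^{-(d+2)}$, in which the highest peaks of $u$ have mass about $\eps^{-(d+2)/\alpha}$. We cut this volume into nearly independent blocks. The birth of a peak in a block depends on all of $\sigma$, and we do not compute its probability. The last stage of its growth is almost linear, however, and this stage alone determines the shape of the L\'evy measure.

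\subsection{The tail of the stationary solution}

\begin{proposition}\label{p.tail}
Suppose $\ell>\beta_2$, and let $\pi(x)=\PP(m_0(|Z(0)|)>x)$. For every $q>\alpha$,
\[
0<\pi(x)\les(x'/x)^q\,\pi(x'),\qquad1\le x\le x'.
\]
\end{proposition}

For any $b_1<\ell_+<b_2$, we can decompose
\begin{equation}\label{e.oneside}
\sigma(x)=c(x)x+r(x),\qquad b_1\vee0\le c\le b_2,\quad|r(x)|\les1+x^-.
\end{equation}
If a solution has $\bar u(s)\ge0$, then \eqref{e.duh} with a bounded $r$ gives $\E_s(\bar u^-(t,x))^2\le C_{t-s}$. Applying \eqref{e.duh} again, now with \eqref{e.oneside}, we get
\begin{equation}\label{e.lin}
\bar u(t)=S^c_{s,t}\bar u(s)+\zeta(t),\qquad b_1\vee0\le c\le b_2,\quad\E_s\zeta(t,x)^2\le C_{t-s}.
\end{equation}
The analogous statements hold on the negative side, with $\ell_-$ and the opposite sign of $c$.

\begin{proof}[Proof of Proposition~\ref{p.tail}]
Let $\pi_\pm(x)=\PP(m_0(Z^\pm(0))>x)$.

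\emph{Step 1: $\pi_+$ is positive.} Under an equivalent measure, with expectation $\E^h$, the noise has drift $hR*\one_{Q_0}$ during $[0,1]$, where $h>0$. Then
\[
\E^hZ(t)=1+h\int_0^tP_{t-s}\big[(R*\one_{Q_0})\,\E^h\sigma(Z(s))\big]\dd s\ge1,\qquad 0\le t\le1.
\]
By \eqref{e.lower}, $\E^h\sigma(Z)\ge c_0^2$, so $\E^hm_0(Z(1))\gtrsim h$. As $h$ is arbitrary, $m_0(Z(1))$ is not bounded above.

\emph{Step 2: growth in the linear equation.} Choose an admissible $p$ and $q_1\in(\alpha,2)$ with $(q_1-1)p/(p-1)<q$. Choose $b_2>\ell$ satisfying \eqref{e.open}. By Lemma~\ref{l.basic}(i), cubes at distance more than $t^2$ contribute $O(1)$ to $\|\bar M^\ell_t\|_{q_1}$. So Proposition~\ref{p.linear}(iv) gives, for large $t$, a site $z$ such that $m=m_z(S^\ell_{0,t}\one_{Q_0})$ satisfies
\[
e^{c_0t}\le\E m^{q_1}=q_1(q_1-1)\int_0^\infty K^{q_1-2}\,\E(m-K)^+\dd K .
\]
Also $\E(m-K)^+\le1\wedge(e^{Ct}/K)$. If $\E(m-K)^+\le K^{1-q_1}$ for all $K\ge K_0$, the integral would be $O(t)$. Hence there are $t,z$ and arbitrarily large $K$ with $\E(m-K)^+>K^{1-q_1}$. This persists when $\ell$ is replaced by a slightly smaller $b_1$.

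Let $T=t+1$, let $b_1\le c\le b_2$, and let $f$ be a probability density on $Q_0$. By Lemma~\ref{l.basic}(ii) and (iii), $m'=m_z(S^c_{0,T}f)$ satisfies $\E_0(m'-c_1K)^+\ge c_1K^{1-q_1}$. By \eqref{e.Lp}, $\E_0(m')^p\les1$. If $K$ was chosen large, H\"older's inequality gives
\begin{equation}\label{e.grow}
\PP(m'>2K_1\,|\,\F_0)\ge2K_1^{-q},\qquad K_1=c_1K/2>1.
\end{equation}

\emph{Step 3: growth in the nonlinear equation.} Let $\bar u$ start from $Z^+(0)$. By \eqref{e.lin},
\[
Z(T)\ge S^c_{0,T}Z^+(0)-|\zeta(T)|-(\bar u-Z)(T).
\]
Condition on the increasing event $\{m_0(Z^+(0))>x\}$. By association, the conditional mean of $Z^-(0,y)$ is at most $\E Z^-(0,0)$. With \eqref{e.L1}, this shows that the last two terms have conditional mean at most $C_T$. By \eqref{e.grow} and stationarity,
\[
\pi_+(K_1x)\ge(2K_1^{-q}-C_T/x)\,\pi_+(x).
\]
Iterating, and using Step 1, proves the asserted inequality for $\pi_+$.

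\emph{Step 4: the negative side.} If $\ell_-=\ell$, the same argument applies to $\pi_-$. Otherwise take $b\in(\ell_-,\ell)$ and $p'\in(\alpha,\alpha(b)\wedge2)$, which is possible by Proposition~\ref{p.linear}(i). Compare $u$ with the solution started from $-u^-(n)$ at time $n$. The negative version of \eqref{e.lin} gives
\[
u^-(n+1)\le S^c_{n,n+1}u^-(n)+|\zeta_n|,\qquad|c|\le b,\quad\|\zeta_n(x)\|_2\les1.
\]
Iterating and using \eqref{e.Lp}, we get $\|u^-(n,0)\|_{p'}\les n$. By Theorem~\ref{t.1},
\[
\pi_-(x)\les(n/x)^{p'}+n^{-\eta p}x^{-p}
\]
for every admissible $p$. Take $n$ to be a small power of $x$, and then $p$ close to $\alpha$. This gives $\pi_-(x)\les x^{-\alpha-c_0}\les\pi_+(x)$. In both cases we conclude from $\max_\pm\pi_\pm(x)\le\pi(x)\le\pi_+(x/2)+\pi_-(x/2)$.
\end{proof}

\subsection{Reduction to independent blocks}
Let $L=\lfloor\eps^{-\gamma}\rfloor$ with $\gamma=1/(10d+10)$. Let $\T$ be the torus of side $L^2$, and let $w$ be the solution on $[0,L]\times\T$ with $w(0)\equiv1$. Its noise is a white noise on $\T$ convolved with $\phi$. Lemmas~\ref{l.basic}--\ref{l.CO} hold on $\T$ with the same proofs. Put
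\[
Y_t=\int_\T(w(t)-1)=\int_0^t\!\!\int_\T\sigma(w)\dd W,\quad Y=Y_L,\quad V=L^{2d+1},\quad N_\eps=\eps^{-(d+2)}/V .
\]
Define $a=a_\eps$ and a probability measure $\mu_\eps$ by
\[
N_\eps\,\E\psi(Y/a)=1,\qquad\mu_\eps(\dd y)=N_\eps\,\psi(y)\,\PP(Y/a\in\dd y).
\]
Tile $\R_+\times\R^d$ by translates $B$ of $[0,L)\times[0,L^2)^d$. Periodizing the white noise in each block gives independent copies $Y_B$ of $Y$. Let $G_B$ be the value of $G(\eps^2\cdot,\eps\cdot)$ at the center of $B$.

\begin{proposition}\label{p.scale}
We have $a=\eps^{-(d+2)/\alpha+o(1)}$, and the measures $\mu_\eps$ are tight. For $q>\alpha$ and $0<x\le1$,
\begin{equation}\label{e.small}
\limsup_{\eps\to0}N_\eps\,\E\psi\big(Y/(xa)\big)\le C_qx^{-q}.
\end{equation}
\end{proposition}

\begin{proposition}\label{p.block}
$a^{-1}\big(I_\eps(G)-\sum_BG_BY_B\big)\to0$ in probability.
\end{proposition}

\begin{proposition}\label{p.levy}
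Let $\mu$ be a limit point of $\mu_\eps$, and let $\nu=\mu/\psi$ on $\R\setminus\{0\}$. There are $k_\pm\ge0$ such that $\nu(\{\pm y'>y\})=k_\pm y^{-\alpha}$ for all $y>0$. If $\alpha<2$ and $\ell_-<\ell$, then $k_-=0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t.2}(ii) and (iii)]
Take a sequence along which $\mu_\eps\Rightarrow\mu$. Since $\E Y=0$,
\[
N_\eps\big(1-\E e^{i\lambda Y/a}\big)=\int\frac{1-e^{i\lambda y}+i\lambda y}{\psi(y)}\mu_\eps(\dd y).
\]
The integrand is continuous, equals $\lambda^2$ at $y=0$, and is $O(|\lambda|+\lambda^2)$. The integral thus converges, locally uniformly in $\lambda$, to the same integral $\Xi(\lambda)$ against $\mu$. By Proposition~\ref{p.block} and independence,
\[
\E e^{iI_\eps(G)/a}\to e^{-\iint\Xi(G)}.
\]
If $\alpha=2$, then $\int\psi\,\dd\nu\le1$ forces $k_\pm=0$. So $\mu=\delta_0$ and $\Xi(\lambda)=\lambda^2$.

If $\alpha<2$, then \eqref{e.small} with $q<2$ gives $\mu(\{0\})x^{-2}\les x^{-q}$, so $\mu(\{0\})=0$. Since $\mu$ has mass one, $k_++k_-$ depends only on $\alpha$. Hence $\Xi=C_\alpha\Xi_{\alpha,\varrho}$, where $\varrho=(k_+-k_-)/(k_++k_-)$ is the limit of $\varrho_\eps=\int\sgn\dd\mu_\eps$. If $\ell_-<\ell_+$, then $\varrho=1$.

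In both cases $|\E e^{iI_\eps(G)/a_\eps}|\to\exp(-C_\alpha\iint|G|^\alpha)$ without passing to a subsequence. Also $I_{r\eps}(G)=I_\eps(G(r^2\cdot,r\cdot))$. Convergence of types gives $a_{r\eps}/a_\eps\to r^{-(d+2)/\alpha}$. We take $\mathcal L(\eps)$ to be the appropriate constant multiple of $\eps^{(d+2)/\alpha}a_\eps$.
\end{proof}

To prove the three propositions, we first transfer our estimates to $\T$. The \emph{core} of $[0,L^2)^d$ is the union of its unit cubes at distance at least $L^{3/2}$ from the boundary.

\begin{lemma}\label{l.torus}
{\rm(i)} If the white noises of $u$ and $w$ agree on $[0,L^2)^d$, then $\|w(t,x)-u(t,x)\|_2\les e^{-L}$ for $t\le L$ and $x$ in the core.

{\rm(ii)} Let $1<p\le2$. Either bound in \eqref{e.open}, if valid on $\R^d$, is valid on $[0,L]\times\T$ uniformly in $L$.

{\rm(iii)} Suppose $p,b$ satisfy \eqref{e.open}. On $\T$, let $\dd\zeta=\Delta\zeta\,\dd t+(c\zeta+r)\dd W$, with $\zeta(\tau)=0$ at a stopping time $\tau$. If $|c|\le b$ and $|r(t)|_2\le A$, then $\E_\tau\sup_{\tau\le t\le L}|\zeta(t)|_1^p\les(L^{d+1}A)^p$.
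\end{lemma}

\begin{proof}
(i) Extend $w$ periodically. The mollified noises agree outside a set $\mathcal O$ at distance at least $L^{3/2}/2$ from the core. All second moments are at most $Ce^{CL}$. So $h=\E|w-u|^2$ satisfies $h(t)\les\int_0^tP_{t-s}(h(s)+e^{CL}\one_{\mathcal O})\dd s$. Iteration gives $h\les e^{CL-c_0L^2}$ on the core.

(ii) In the Feynman--Kac formula, the weights of paths that stay within $L^2/4$ of their starting point have the same joint law on $\T$ and on $\R^d$. The other paths carry a total mass of $L^2(\Omega)$ norm $O(e^{CL-c_0L^3})$.

(iii) Split $r$ into at most $L$ pieces, supported on successive unit time intervals. During its own interval, each resulting piece $\zeta_j$ satisfies the energy estimate $\E_\tau\sup|\zeta_j|_2^2\les A^2$. Also $|\zeta_j|_1\le L^d|\zeta_j|_2$. Afterwards $\zeta_j$ evolves by $S^c$, so \eqref{e.Lp} and Doob's inequality apply. Sum over $j$.
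\end{proof}

By (i) and stationarity on $\T$, $\|w(t,x)\|_p\les1$ for admissible $p$. Moreover, $m_0(|w(t)|)$ can be coupled with $m:=m_0(|Z(0)|)$ so that
\begin{equation}\label{e.couple}
\|m_0(|w(t)|)-m\|_p\les(1+t)^{-\eta},\qquad t\le L.
\end{equation}
Writing $\sigma(w)=cw+r$ with $r$ bounded, (ii) and (iii) give, for any stopping time $\tau\le L$,
\begin{equation}\label{e.restart}
\begin{aligned}
\E_\tau\sup_{\tau\le t\le L}|w(t)|_1^p&\les|w(\tau)|_1^p+V^p,\\
\E_\tau\int_\tau^L\sum_zm_z(|w(t)|)^p\dd t&\les|w(\tau)|_1^p+V^{p+1}.
\end{aligned}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p.scale}]
Let $p$ be admissible. Lemma~\ref{l.cell} gives $\E|Y|^p\les V$. In the other direction, by \eqref{e.lower},
\[
\E|Y|\gtrsim\E\la Y\ra_L^{1/2}\gtrsim V^{-1/2}\iint\E\sigma(w)\gtrsim V^{1/2}
\]
would follow from the Burkholder--Davis--Gundy inequality with $\sup_t|Y_t|$ in place of $|Y|$. To bound $Y$ itself, test it against the Gaussian variable $\xi=\int_0^L\int_\T\dd W$. We have $\E[Y\xi]=|R|_1\iint\E\sigma(w)\gtrsim V$ and $\E\xi^2\asymp V$. By the $L^p$ bound and Gaussian tails, $\E[|Y\xi|;|\xi|>V^{1/2}\log V]\to0$. Hence $\E|Y|\gtrsim V^{1/2}/\log V$. By Jensen's inequality and the definition of $a$,
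\begin{equation}\label{e.apriori}
\eps^{-(d+2)/2}/\log(1/\eps)\les a\les\eps^{-(d+2)/p}.
\end{equation}
In particular $V^4=o(a)$ and $(V/a)^{2p}=o(1/N_\eps)$.

Let $\tau$ be the first time that $|w|_1\ge a$. The event $\{\sup_t|w^+|_1\ge a/4\}$ is increasing, and $\{\sup_t|w^-|_1\ge a/4\}$ is decreasing. By association and \eqref{e.restart}, both occur with probability $O((V/a)^{2p})$. If $\tau\le L$ and they do not both occur, then $|Y_\tau|\ge a/3$. Doob's inequality for $\psi(Y_t/a)$ therefore gives $\PP(\tau\le L)\les1/N_\eps$. By \eqref{e.restart},
\[
N_\eps\,\E\big[|Y/a|^p;|Y|>2a\big]\les1,
\]
which proves tightness.

If $\alpha=2$, the other claims follow from \eqref{e.apriori} with $p\uparrow2$, and from $\psi(y/x)\le x^{-2}\psi(y)$. Assume now $\alpha<2$.

Before $\tau$ no cube has mass above $a$. The second bound in \eqref{e.restart} thus gives
\[
\int_0^L\sum_z\E\big(m_z(|w(t)|)-a\big)^+\dd t\les a/N_\eps .
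\]
So for some $t\in[L/2,L]$ we have $\E(m_0(|w(t)|)-a)^+\les a\eps^{d+2}$. By Proposition~\ref{p.tail} and \eqref{e.couple},
\[
a^{1-q}\les a\,\pi(3a)\le\E(m-2a)^+\les a\eps^{d+2}+a^{1-p}L^{-\eta p}.
\]
If $p$ and $q$ are close enough to $\alpha$, the last term is $o(a^{1-q})$ by \eqref{e.apriori}, and it can be dropped. Hence $a^q\gtrsim\eps^{-(d+2)}$ for all $q>\alpha$. With \eqref{e.apriori}, this gives the size of $a$.

We have also shown that $\int_{2a}^\infty\pi\les a\eps^{d+2}$. Proposition~\ref{p.tail} then gives $\pi(s)\les(a/s)^q\eps^{d+2}$ for $0<s\le3a$. For $\alpha<q<2$,
\[
\E\psi\Big(\frac m{xa}\Big)\les\int_0^\infty\Big(\frac s{(xa)^2}\wedge\frac1{xa}\Big)\pi(s)\dd s\les x^{-q}\eps^{d+2}.
\]
Note that $P_2|w|(0)$ is at most a constant times a convex combination of cube masses. Lemma~\ref{l.cell}, convexity and \eqref{e.couple} yield
\[
N_\eps\E\psi\Big(\frac Y{xa}\Big)\les\eps^{-(d+2)}\Big[\E\psi\Big(\frac m{xa}\Big)+(xa)^{-2}+(xa)^{-p}L^{-\eta}\Big].
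\]
For $p$ close to $\alpha$, the last two terms contribute $o(1)$. This proves \eqref{e.small}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.block}]
We modify $I_\eps(G)$ in five steps and bound the $p$-th moment of each change. Lemma~\ref{l.cell} is used in the first three.
\begin{enumerate}
\item Replace $G(\eps^2\cdot,\eps\cdot)$ by $G_B$ on each block. This costs $O(\eps^{-(d+2)}\eps L^2)$, since $G$ is smooth and rapidly decaying apart from finitely many jumps in time.
\item Restrict the integral to the cores. This costs $O(\eps^{-(d+2)}L^{-1/2})$.
\item On each time interval $[jL,(j+1)L)$, replace $u$ by the flat solution started at $jL$. By Proposition~\ref{p.sync}, this costs $O(\eps^{-(d+2)}L^{-\eta})$.
\item On each core, replace that solution by the periodic solution of the block. By Lemma~\ref{l.torus}(i), the cost is smaller than any power of $\eps$.
\item Restore the rest of each periodic integral. The added terms are independent and centered, with $p$-th moments $O(|G_B|^pVL^{-1/2})$. As $p\le2$, their sum costs $O(\eps^{-(d+2)}L^{-1/2})$.
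\end{enumerate}
The result is $\sum G_BY_B$, and the total cost is $O(\eps^{-(d+2)+\gamma\eta})$. Since $\gamma\eta$ does not depend on $p$, this is $o(a^p)$ for $p$ close to $\alpha$.
\end{proof}

\subsection{The L\'evy measure}
For $0\le b\le\ell$, let $\mathcal M_b$ be the family of random variables $|S^b_{0,t}f|_1$ on $\T$. Here $L$ is any large integer, $t\le L$, and $f$ is any probability density. By Lemma~\ref{l.torus}(ii), this family is bounded in $L^p$ whenever $p\le2$ and $p<\alpha(b)$.

\begin{lemma}\label{l.ehr}
For every $\omega>0$ there are $\delta>0$ and $K_0$ such that, for all $M\in\mathcal M_b$, $K\ge K_0$ and $\lambda\in[1,2]$,
\begin{equation}\label{e.ehr}
\big|\PP(M>\lambda K)-\lambda^{-\alpha}\PP(M>K)\big|\le\omega\,\PP(M>K)+K^{-\alpha-\delta}.
\end{equation}
\end{lemma}

\begin{proof}
By the Feynman--Kac formula, $M$ is an average of exponentials of affine functions of the noise. So is its conditional expectation given finitely many Gaussian coordinates, and the moment bounds persist. By martingale convergence we may therefore assume that $\log M$ is a convex function on $\R^n$, equipped with the standard Gaussian measure.

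Let $\Phi$ be the standard normal distribution function. Ehrhard's inequality \cite{E} states that $\Phi^{-1}\circ\PP$ is concave under Minkowski combinations of convex sets. Hence $h(s)=\Phi^{-1}(\PP(\log M\le s))$ is concave.

The moment bounds give $h(s)\ge\sqrt{2(\alpha-\delta)s}$ for large $s$, uniformly in $M$. If $\PP(M>K)\le K^{-\alpha-\delta}$, then \eqref{e.ehr} is trivial. Otherwise $h(s_0)\le\sqrt{2(\alpha+\delta)s_0}$ at $s_0=\log K$. The slope of $h$ over $[s_0,s_0+\log\lambda]$ lies between the slopes of the two chords joining $s_0$ to $(1\pm\sqrt\delta)s_0$. Therefore
\[
h(s_0+\log\lambda)-h(s_0)=\big(1+O(\sqrt\delta)\big)\sqrt{\alpha/(2s_0)}\,\log\lambda .
\]
Since $1-\Phi(h)\sim e^{-h^2/2}/(h\sqrt{2\pi})$, the ratio $\PP(M>\lambda K)/\PP(M>K)$ equals $\lambda^{-\alpha}+O(\sqrt\delta)+o(1)$ as $K\to\infty$.
\end{proof}

Inequality \eqref{e.ehr} passes to mixtures of laws and to their weak limits.

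\begin{proof}[Proof of Proposition~\ref{p.levy}]
We treat the positive side using only $\ell_+\le\ell$, so that the negative side follows by reflection. Fix $x\in(0,1)$. Let $\tau$ be the first time that $Y_t=xa$, and let $E=\{\tau\le L\}$. By Doob's inequality and \eqref{e.small}, along a further subsequence $N_\eps\PP(E)\to D_x\le C_qx^{-q}$.

We claim that, given $E$, the law of $Y/(xa)$ is within L\'evy distance $o(1)$ of a mixture of laws from $\mathcal M_{\ell_+}$.

Let $A=\sup_{t\le L}|1+w^-(t)|_2$. By \eqref{e.duh} and Lemma~\ref{l.basic}(i),
\[
(\E_{n-1}|w(n)|_2^2)^{1/2}\les L^d+|w(n-1)|_1.
\]
The energy estimate on each $[n,n+1]$ then gives $\E A\les LV$. As $A$ is decreasing in $w$ and $E$ is increasing, association gives
\[
\PP(A>L^2V\,|\,E)\le\PP(A>L^2V)\to0.
\]

Take $b_1<\ell_+<b_2<b$, where $b>\ell$ satisfies \eqref{e.open} for some admissible $p$. Using \eqref{e.oneside} after time $\tau$, write
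\[
w(L)=S^c_{\tau,L}w^+(\tau)-S^c_{\tau,L}w^-(\tau)+\zeta(L).
\]
Apply Lemma~\ref{l.torus}(iii), with $r$ switched off once $|1+w^-|_2$ exceeds $L^2V$. Given $E$, the last two terms then have $L^1(\T)$ norm $O(V^3)=o(a)$ in probability, and $|w^+(\tau)|_1/(xa)\to1$. So, in conditional probability,
\[
\frac Y{xa}-|S^c_{\tau,L}f|_1\to0,\qquad f=\frac{w^+(\tau)}{|w^+(\tau)|_1}.
\]

Write $M^{(c)}=|S^c_{\tau,L}f|_1$. By Lemma~\ref{l.basic}(ii), given $\F_\tau$, both $M^{(c)}$ and $M^{(\ell_+)}$ lie between $M^{(b_1\vee0)}$ and $M^{(b_2)}$ in convex order. For constants $b'\le b$ we have $M^{(b')}=\mathsf T_{b'/b}M^{(b)}$, where $\mathsf T_r$ multiplies the $n$-th Wiener chaos by $r^n$. The map $r\mapsto\mathsf T_r$ is norm continuous on $[0,1)$ in $L^2$, and by interpolation with $L^1$ also in $L^p$. Consequently
\[
\sup_k\big|\E_\tau(M^{(c)}-k)^+-\E_\tau(M^{(\ell_+)}-k)^+\big|\to0\quad\text{as }b_2-b_1\to0,
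\]
uniformly in $L$, $\tau$ and $f$. Taking difference quotients in $k$ shows that the two conditional laws are close in L\'evy distance. This proves the claim.

For $y>x$ we have $\{Y>ya\}\subset E$. Apply \eqref{e.ehr} with $K=y/x$ to a limit of the mixtures, and multiply by $D_x$. For fixed $y$ and small $x$,
\[
\big|\nu(\lambda y,\infty)-\lambda^{-\alpha}\nu(y,\infty)\big|\le\omega\,\nu(y,\infty)+C_qx^{-q}(x/y)^{\alpha+\delta}.
\]
Choose $q\in(\alpha,\alpha+\delta)$, let $x\to0$, and then let $\omega\to0$. We get $\nu(\lambda y,\infty)=\lambda^{-\alpha}\nu(y,\infty)$ for $\lambda\in[1,2]$, which is the power law.

Finally, suppose that $\alpha<2$ and that the slope on the side considered is less than $\ell$. The mixtures are then bounded in $L^{p'}$ for some $p'>\alpha$. So $\nu(y,\infty)\les x^{-q}(x/y)^{p'}$. Taking $q<p'$ and $x\to0$ shows that this side of $\nu$ vanishes.
\end{proof}

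\begin{remark}\label{r.sharp}
For each $\ell\in(\beta_2,\beta_c)$ there is $\sigma$ with $\sigma'(x)\to\pm\ell$ as $x\to\pm\infty$, for which $\mathcal L$ is unbounded and $\varrho_\eps$ accumulates at both $1$ and $-1$.

To see this, construct positive $C^1$ functions $\sigma_k$, for large $k$, as follows. Let $\sigma_k=\sigma_{k-1}$ on $[-x_k,x_k]$. Outside this interval let $\sgn(x)\sigma_k'(x)$ lie in $[\ell,\ell+\frac1{k-1}]$, and eventually equal $\ell+\frac1k$ on the side $(-1)^k$ and $\ell$ on the other. Fix $t$ and a nonzero $g\geq0$. Since $\alpha(\ell+\frac1k)<\alpha(\ell)$, Theorem~\ref{t.2}(iii) gives $\eps_k<1/k$ and $s_k\ge k\eps_k^{d-(d+2)/\alpha(\ell)}$ such that, for $\sigma_k$, the law of $X_{\eps_k}(t,g)/s_k$ is within $1/k$ of the standard stable law of index $\alpha(\ell+\frac1k)$ and skewness $(-1)^k$.

For fixed $\eps$, the variable $X_\eps(t,g)$ is continuous in $L^2$ under locally uniform convergence of uniformly Lipschitz coefficients. So we can choose $x_{k+1}$ so large that all later changes move this law by at most $1/k$. By Lemma~\ref{l.renewal}, $\alpha(\ell+\frac1k)\to\alpha(\ell)$. Thus $\sigma=\lim\sigma_k$ has the stated properties.
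\end{remark}

\section{Proof of Proposition~\ref{p.linear}}\label{s.linear}

Nelson's hypercontractivity theorem states that $\|\mathsf T_rA\|_q\le\|A\|_p$ when $q-1\le(p-1)/r^2$. As $M^{b'}_t=\mathsf T_{b'/b}M^b_t$, part (i) follows. The same identity shows that $M^b$ is uniformly integrable for every $b<\beta_c$.

Recall that $\E(M^b_t)^2=\mathbf E\exp\big(b^2\int_0^tR(D_s)\dd s\big)$, where $D$ has generator $2\Delta$. Expanding the exponential identifies $\beta_2^{-2}$ with the top eigenvalue of the compact operator $R^{1/2}(-2\Delta)^{-1}R^{1/2}$. Thus $2\Delta+b^2R\le0$ on $L^2(\R^d)$ if and only if $b\le\beta_2$.

\begin{proof}[Proof of (iv)]
Let $q>1$, and suppose that the nondecreasing function $h(t)=\E(\bar M^b_t)^q$ does not grow exponentially. We show that $\alpha(b)\ge q$. Let $v(t)=S^b_{0,t}\one_{Q_0}$, and let $\tau_K$ be the first time that $\max_zm_z(v)\ge K$. The strong Markov property and Lemma~\ref{l.basic}(iii) give
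\[
h(t+T+1)\ge\PP(\tau_K\le T)(c_1K)^qh(t).
\]
Hence $\PP(\tau_K<\infty)\le(c_1K)^{-q}$.

Since $b>\beta_2$, the operator $2\Delta+b^2R$ has a positive principal Dirichlet eigenvalue on a large ball. Extend the eigenfunction by zero, mollify it slightly, and multiply by a large constant. We obtain $0\le\Theta\in C_c^\infty$ with $(2\Delta+b^2R)\Theta\ge b^2R$. By It\^o's formula, $(\bar M^b)^2-\la v,\Theta*v\ra$ is a local supermartingale.

Start it when $\bar M^b$ first reaches $K$, if this happens before $\tau_{\delta K}$. Stop it when $\bar M^b$ reaches $2K$, or at $\tau_{\delta K}$. In between, $\la v,\Theta*v\ra\les\delta K^2$, so the increment of $\bar M^b$ has variance $O(\delta K^2)$. Therefore
\[
\PP(\sup\bar M^b\ge2K)\le C\delta\,\PP(\sup\bar M^b\ge K)+(c_1\delta K)^{-q}.
\]
For small $\delta$, iteration gives $\PP(\sup\bar M^b\ge K)\les K^{-q}$. By Lemma~\ref{l.basic}(i) on $[0,1]$ and Minkowski's inequality, $\|M^b_{t+1}\|_p\les\|\bar M^b_t\|_p$. So $\alpha(b)\ge q$.
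\end{proof}

\begin{proof}[Proof of (iii), given (ii)]
By (i) and (ii), it suffices to show $\alpha(b)\ge1+2/d$ for $\beta_2<b<\beta_c$. Let $v(t)=S^b_{0,t}1$. For $r\ge1$, consider the mean one martingale $N_t=P_{2r^2-t}v(t)(0)$, $t\le r^2$. By uniform integrability there is $A$ such that $\PP(m_z(v(t))\ge\frac12,\ N_t\le A)\ge c_0$, uniformly in $z,t,r$.

Let $s\ge1$ and $t+s\le r^2$. Then
\[
N_{t+s}\ge c_0r^{-d}\sum_{|z|\le r}\big\la\one_{\{|\cdot-z|\le r\}},S^b_{t,t+s}(v(t)\one_{Q_z})\big\ra .
\]
The function $(x-A)^+$ is convex and superadditive on $\R_+$. By Lemma~\ref{l.basic}(iii),
\begin{align*}
\E(N_{t+s}-A)^+-\E(N_t-A)^+&\ge\E\big[(N_{t+s}-A)^+;N_t\le A\big]\\
&\ge c_0\,\E(\bar M^b_{s-1}-Cr^d)^+-Cs/r^2 .
\end{align*}
The last term bounds the mean mass that travels farther than $r$. Sum over $\lfloor r^2/s\rfloor$ consecutive time intervals. The left sides add up to at most one. Thus $\E(\bar M^b_{s-1}-K)^+\les sK^{-2/d}$ for all $K\ge1$, the case $s>r^2$ being trivial. It follows that $\E(\bar M^b_{s-1})^q\les s$ for $q<1+2/d$, and (iv) completes the proof.
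\end{proof}

For (ii), let $b=\beta_2$ and $\mathcal H=2\Delta+b^2R\le0$. The top eigenfunction mentioned above gives $\Theta>0$ with $\Theta=(-2\Delta)^{-1}(b^2R\Theta)$. Thus $\mathcal H\Theta=0$ and $\Theta\asymp(1+|x|)^{2-d}$. Put $\mathbf v=2\nabla\log\Theta$. Then $|\nabla\mathbf v|\les(1+|x|)^{-2}$, and $|\mathbf v|\asymp|x|^{-1}$ outside a centered ball $\mathbb B\supset\operatorname{supp}R$.

Under $\mathbf P_x$, let $X,X'$ be independent Brownian motions with generator $\Delta$, with $D=X-X'$ starting at $x$. Let $\QQ_x$ have density $e^{b^2\int_0^tR(D)}\Theta(D_t)/\Theta(x)$ on $[0,t]$. We use the same symbol for its expectation. Under $\QQ_x$:
\begin{itemize}
\item $X$ and $X'$ have drifts $\mathbf v(D)$ and $-\mathbf v(D)$;
\item $D$ is a recurrent diffusion, reversible for $\Theta^2\dd x$;
\item $X+X'$ is a Brownian motion independent of $D$.
\end{itemize}
Let $\tau$ be the hitting time of $\mathbb B$ by $D$. We have
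\[
\QQ_x(s\le\tau\le t)\les\Theta(x)^{-1}\int_s^{t+1}\mathbf P_x(D_r\in\mathbb B)\dd r .
\]
For $T\ge1$ and $\delta\le1/2$ this gives
\begin{equation}\label{e.hit}
\QQ_x(\tau\le T)\les e^{-c_0|x|^2/T},\qquad\QQ_x\big((1-\delta)T\le\tau\le T\big)\les\delta+1/T .
\end{equation}

The next lemma says that a meeting of the two paths can be detected from one of them.

\begin{lemma}\label{l.test}
For every $\omega>0$ there are $T\ge1$ and an event $A$, determined by the increments of $X$ on $[0,T]$, such that $\mathbf P_0(A)\le\omega$ and $\sup_x\QQ_x(\tau\le T,A^c)\le\omega$.
\end{lemma}

\begin{proof}
Let $k\in C_c^\infty((0,r))$, to be chosen. Put $\xi_t=\int_0^tk(t-s)\dd X_s$ and $\mathcal N=\int_0^T\xi_t\cdot\dd X_t$. For large $C_\omega$, the event $A=\{|\mathcal N|>C_\omega|k|_2\sqrt T\}$ has $\mathbf P_0(A)\le\omega$.

Let $h(x)=\QQ_x[\xi_r\cdot\mathbf v(D_r)]$. Subtracting and adding $\mathbf v(x)$ shows that $|h(x)|\le C_k(1+|x|)^{-2}$. The variables $\xi_t\cdot\mathbf v(D_t)-h(D_{t-r})$ are orthogonal at time distance more than $r$. Hence
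\begin{equation}\label{e.err}
\QQ_x\Big(\mathcal N-\int_0^Th(D_t)\dd t\Big)^2\le C|k|_2^2T+C_k\Big(1+\int_0^T(\QQ_x|\mathbf v(D_t)|^4)^{1/2}\dd t\Big).
\end{equation}
The last integral is $O(T)$. In $d=3$ it is $o(T)$ uniformly in $x$, because $D$ is null recurrent and $\mathbf v$ vanishes at infinity. Here and below, uniformity follows from the strong Markov property and the fact that the laws of $D_1$, for $x$ in a compact set, are dominated by one finite measure with a density.

In the definition of $h$ we may replace $\dd X$ by $\frac12\dd D$. Reversing time on $[0,r]$ gives
\[
\int h\,\Theta^2=-\int k(s)\Upsilon(s)\dd s,\qquad\Upsilon(s)=4\la\nabla\Theta,e^{s\mathcal H}\nabla\Theta\ra>0 .
\]
To justify this, insert a smooth cutoff of $D_0$ at radius $n$. Moving the cutoff from one endpoint to the other costs $O(n^{2-d})$.

In $d=3$, since $2\Delta\le\mathcal H\le0$, we have for small $\lambda$
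\[
\int_0^\infty e^{-\lambda s}\Upsilon(s)\dd s\ge4\la\nabla\Theta,(\lambda-2\Delta)^{-1}\nabla\Theta\ra\gtrsim\lambda^{-1}\int_{|y|^2\le\lambda}|y|^{-2}\dd y\gtrsim\lambda^{-1/2}.
\]
The Laplace transform of an $L^2$ function is $o(\lambda^{-1/2})$, so $\Upsilon\notin L^2(\R_+)$. Thus $\int k\Upsilon/|k|_2$ can be made arbitrarily large when $d=3$.

By \eqref{e.hit}, up to probability $\omega/4$ we may assume $|x|\le T$ and $\tau\le(1-\delta)T$, with $\delta$ depending only on $\omega$. Before $\tau$, the process $\log\Theta(D)$ is bounded above and has drift $|\mathbf v|^2/2$. So $\QQ_x\int_0^\tau|h(D)|\le C_k\log T$.

For $y\in\mathbb B$, the first visit to $\mathbb B$ after time $1$ is later than $t$ with $\QQ_y$-probability at most $CP_{2t}\Theta(y)\les t^{1-d/2}$. So $n$ such returns take time $O(n^2)$ in probability if $d=3$, and $o(n^2)$ if $d\ge4$. After each return, $D$ stays in $2\mathbb B$ for a unit time with probability bounded below. Hence, for large $T$ and up to probability $\omega/4$, the time spent in $2\mathbb B$ during $[\tau,T]$ is at least $\delta'\sqrt T$. Here $\delta'>0$ is independent of $k$ if $d=3$, and may be taken arbitrarily large if $d\ge4$.

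By the ratio ergodic theorem, the ratio of $\int_\tau^Th(D)$ to this occupation time tends to $\int h\Theta^2/\int_{2\mathbb B}\Theta^2$. Up to a further probability $\omega/4$, therefore,
\[
\int_0^Th(D_t)\dd t\le-c_0\delta'\sqrt T\int k\Upsilon .
\]
If $d=3$, choose $k$ with $\int k\Upsilon/|k|_2$ large. If $d\ge4$, choose any nonzero $k\ge0$, and then $\delta'$ large. For large $T$, \eqref{e.err} and Chebyshev's inequality finish the proof.
\end{proof}

\begin{proof}[Proof of (ii)]
Fix $\vartheta\in(2/d,1)$, and take $T,A$ from Lemma~\ref{l.test} with $\omega$ small. Let $H_i=b^2\int_{iT}^{(i+1)T}R(D_s)\dd s$. Size-biasing the noise along $X$, and then applying Jensen's inequality to the noise, gives
\[
\E(M^b_t)^{1+\vartheta}\le\mathbf E_X\big(\mathbf E_{X'}e^{\sum_{i\ge0}H_i}\big)^\vartheta .
\]
Bound $H_0$ by $CT$ and expand $\prod_{i\ge1}(1+(e^{H_i}-1))$. In each term, group the chosen indices into maximal runs. After a gap of $j\ge1$ intervals, the density of $X'$ is at most $C(jT)^{-d/2}$. Define
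\[
\mathcal R_n=T^{-d/2}\int\mathbf E_{X'}\Big[\prod_{0\le i<n}(e^{H_i}-1)\,\Big|\,D_0=x\Big]\dd x .
\]
This depends only on the increments of $X$ on $[0,nT]$, so different runs give independent factors. The function $y^\vartheta$ is subadditive and $\sum j^{-d\vartheta/2}<\infty$. Hence
\begin{equation}\label{e.runs}
\sup_t\E(M^b_t)^{1+\vartheta}\le e^{CT}\sum_{j\ge0}\Big(C\sum_{n\ge1}\mathbf E\mathcal R_n^\vartheta\Big)^j .
\end{equation}

Let $g_i=\omega^{(1-\vartheta)/\vartheta}$ if the increments of $X$ on the $i$-th interval lie in $A$, and $g_i=1$ otherwise. Then $\mathbf Eg_i^{-\vartheta/(1-\vartheta)}\le2$. H\"older's inequality gives $\mathbf E\mathcal R_n^\vartheta\le2^n(\mathbf E[\mathcal R_n\prod_{i<n}g_i])^\vartheta$, and
\[
\mathbf E\Big[\mathcal R_n\prod_{i<n}g_i\Big]=T^{-d/2}\int\Theta(x)\,\QQ_x\Big[\Theta(D_{nT})^{-1}\prod_{i<n}(1-e^{-H_i})g_i\Big]\dd x .
\]
The product vanishes unless $D$ visits $\mathbb B$ in every interval. Apply H\"older's inequality with three equal exponents, using the following bounds.
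\begin{itemize}
\item A visit in the first interval has probability $O(e^{-c_0|x|^2/T})$, by \eqref{e.hit}.
\item On the event of a visit in the last interval, $\Theta(D_{nT})^{-1}$ has $L^3$ norm $O(T^{d/2-1})$, because $y\cdot\mathbf v(y)$ is bounded.
\item By Lemma~\ref{l.test} and the Markov property, the cube of the product has mean at most $(\omega+\omega^{3(1-\vartheta)/\vartheta})^n$.
\end{itemize}
Since $\int\Theta(x)e^{-c_0|x|^2/T}\dd x\les T$, the powers of $T$ cancel, and
\[
\mathbf E\mathcal R_n^\vartheta\le C\,2^n\big(\omega+\omega^{3(1-\vartheta)/\vartheta}\big)^{n\vartheta/3}
\]
with $C$ independent of $n,\omega,T$. For small $\omega$ the series \eqref{e.runs} converges. Thus $\alpha(\beta_2)\ge2$.

Lemma~\ref{l.renewal}, with $\ell=\beta_2$, now gives some $b>\beta_2$ for which $M^b$ is bounded in $L^p$ with $p>1$. So $\beta_c>\beta_2$. If $\alpha(\beta_2)$ exceeded $2$, we could take $p=2$ there, contradicting the definition of $\beta_2$.
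\end{proof}

\end{document}
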